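# Topological embeddability in $\mathbb R^4$ is undecidable for 2-complexes and for closed 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** No algorithm decides whether a finite 2-complex embeds topologically in $\mathbb R^4$. No algorithm decides whether a closed 3-manifold has a locally flat embedding in $S^4$. We encode Diophantine equations in triple linking numbers, which correspond to the order one Whitney tower obstruction, and use Freedman's theory to turn solutions into embeddings.

## 1. Introduction

An *embedding* is an injective continuous map, unless it is called smooth, PL or locally flat.

**Previous results.** Matoušek, Tancer and Wagner [MTW] posed the problem of deciding whether a $k$-complex embeds in $\mathbb R^d$. They name topological embeddability as their main interest, and work with PL embeddings. They proved undecidability for $k\ge d-1\ge4$. For $d=4$ and $k=2,3,4$ they proved NP-hardness, building on [FKT], and suggested that such cases might be undecidable. The case $d=3$ is decidable [MSTW].

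To my knowledge, NP-hardness has remained the best lower bound for $d=4$; see [dMRST, ST]. Parsa [P] proved undecidability of a relative problem, in which part of the embedding is prescribed. Hilbert's tenth problem has been applied to embeddings in high dimensions [MW, FWZ]; a gap in [FWZ] is described in [S].

Which closed 3-manifolds embed in $S^4$ is Problem 3.20 of Kirby's list; see [BB] for the smooth version. In the locally flat category all homology spheres embed, by Freedman, and Crisp and Hillman settled the case of virtually solvable fundamental group. Hillman's book [H] surveys the subject and judges a reduction to familiar invariants unlikely. I know of no undecidability result for this problem.

**Theorem.** *There is an algorithm which, given a polynomial $P$ with integer coefficients, produces triangulations of a compact 4-manifold $X$, a finite 2-complex $K$ and a closed connected orientable 3-manifold $M$, such that the following are equivalent.*

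- (a) *$P$ has an integer zero.*
- (b) *$X$ embeds in $\mathbb R^4$.*
- (c) *$K$ embeds in $\mathbb R^4$.*
- (d) *$M$ has a locally flat embedding in $S^4$.*
- (e) *$M$ embeds in $S^4$.*

Since (a) is undecidable [Ma], **all four embedding problems are undecidable**. In particular, topological embeddability of $k$-complexes in $\mathbb R^4$ is undecidable for $k=2,3,4$.

The PL and smooth problems are not settled here. It does follow that either PL embeddability of 2-complexes in $\mathbb R^4$ is undecidable, or some 2-complex embeds topologically but not piecewise linearly.

**Method.** Our obstructions can be described in the language of Conant, Schneiderman and Teichner [CST]. After ordinary intersections cancel, the remaining obstructions are sums of labelled trees. These trees can be realized at will, and twisted Whitney discs contribute quadratically. The formulas we need correspond to two such trees, and we prove them directly in cohomology.

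The order one tree makes every closed surface impose a quadratic equation on the linking numbers of its curves. The difficulty is to impose linear relations between curves on different surfaces. A membrane bounding a relation would do this, but it lacks the dual sphere that Freedman's theorem requires.

Instead, for each *pair* of relations, we require only that their errors be parallel vectors. The membranes needed for this do have dual spheres. The errors then span at most a line, and the encoding has enough redundancy to ignore a line.

The twisted order two tree, realized by the Whitehead link, supplies a positive definite form. We use it to pass from $X$ to a closed 3-manifold.

## 2. Tools

Manifolds and surfaces are oriented, and coefficients are integers unless stated. We use the following known results.

**(E) Surface embedding** [KPRT, Theorem 1.2]. Let $E$ be a connected 4-manifold with solvable fundamental group. Let $A_j$ be finitely many compact connected surfaces, properly and generically immersed in $E$, with each $\pi_1A_j\to\pi_1E$ onto. Suppose that:

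- $A_j\cdot A_k=0$ for $j\ne k$;
- the signed count of double points of each $A_j$ is zero;
- there are immersed spheres $R_k$ with trivial normal bundles and $A_j\cdot R_k=\delta_{jk}$.

Then the $A_j$ are regularly homotopic, rel boundary, to disjoint locally flat embeddings.

This is a special case of the cited theorem. Solvable groups are good. Surjectivity on $\pi_1$ reduces the equivariant intersection numbers to integers. The Kervaire–Milnor invariant vanishes because the dual spheres are framed. Locally flat surfaces have normal bundles extending given ones on the boundary [FQ, §9.3].

**(F) Finger moves and tubes** [C, B]. Let $\mu$ be a based meridian of a surface in a 4-manifold, and let $h$ be a loop in its complement. A finger move along $h$ adds the relation $[\mu,h\mu h^{-1}]=1$ to the group of the complement. Adding an orientable tube along $h$ adds the relation $[\mu,h]=1$.

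**(N) Nilpotent groups.** The free group on $g_1,\dots,g_m$, modulo all words $[g_l,hg_lh^{-1}]$, is nilpotent of class at most $m$ [Mi]. Finitely many of these words imply that all commutators of weight $m+1$ in the generators vanish. A search therefore finds a finite set $\mathcal R_m$ of such words whose quotient is nilpotent.

In a nilpotent group with $m$ generators, every element of the commutator subgroup is a product of $m$ commutators [DDMS, Lemma 1.23].

**(VK) Van Kampen's theorem** (see [FKT]). For a generic PL map of the 2-skeleton of the 6-simplex to $\mathbb R^4$, the total number of intersections between images of disjoint triangles is odd.

Let $F$ be a closed surface generically immersed in the interior of a compact 4-manifold $W$. A *linking class* of $F$ is a class $\phi\in H^1(W-F)$ whose coboundary in $H^2(W,W-F)$ is dual to $[F]$. It takes the value $\pm1$ on a meridian.

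**Lemma 1.** *If $F_1,F_2,F_3$ have disjoint images and linking classes $\phi_1,\phi_2,\phi_3$, then*
$$\langle\phi_2\phi_3,F_1\rangle+\langle\phi_3\phi_1,F_2\rangle+\langle\phi_1\phi_2,F_3\rangle=\pm\langle\phi_1\phi_2\phi_3,\partial W\rangle. \tag{1}$$

*Proof.* Take disjoint regular neighbourhoods $N_i$ of the images. In the complement of the surfaces, $\partial W$ is homologous to $\sum\partial N_i$. The class $\phi_2\phi_3$ extends over $N_1$, so
$$\langle\phi_1\phi_2\phi_3,\partial N_1\rangle=\langle\delta\phi_1\cup\phi_2\phi_3,[N_1,\partial N_1]\rangle=\langle\phi_2\phi_3,F_1\rangle$$
up to a universal sign. Cyclic permutation gives the other two terms. ∎

By approximation, the left side of (1) vanishes for any three continuous maps of closed surfaces to $S^4$ with disjoint images, where $\phi_i$ is linking number with $F_i$. In the language of [CST], the left side is the coefficient of the order one tree with labels $1,2,3$.

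## 3. Construction of $X$

### 3.1 The equations

Introduce variables for the monomials of $P$. This replaces $P=0$ by an equivalent system
$$B_k(x,x)=0,\qquad x=(x_0,\dots,x_n),\quad x_0=1,$$
where $n\ge1$ and the $B_k(x,x')=\sum_{a,b=0}^nB_{kab}\,x_ax'_b$ are integral bilinear forms. We include among the $B_k$ all the forms
$$x_ax'_0-x_0x'_a. \tag{2}$$
These do not change the solutions.

### 3.2 Grafting

Put $I=[-1,1]$ and $Q=[0,1]\times I$. Let $F$ be a closed surface, and let $c\subset F$ be a nonseparating simple closed curve with annular neighbourhood $N(c)$.

To *graft* $F$ onto a 4-manifold $Z$ along a framed knot in $\partial Z$, attach $F\times Q$ by identifying $N(c)\times\{0\}\times[-\frac12,\frac12]$ with a tubular neighbourhood of the knot. Call $F\times\{1\}\times I$ the *inner face*. We regard curves on $F$ also as curves on the top face $F\times[0,1]\times\{1\}$. Write $c'$ for a parallel copy of $c$ outside $N(c)$.

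Suppose $F$ bounds a handlebody $V$, obtained from a solid torus $V_0$ with longitude $c$ by adding 1-handles away from $c$. A collar of $\partial V$ gives $F\times Q\subset V\times I$. Attaching $V_0\times I$ to $Z$ only adds a collar to part of $\partial Z$. Hence $Z\cup(V\times I)$ is $Z$ with 1-handles attached.

A smooth embedding $Z\subset S^4$ therefore extends over $V\times I$, with the 1-handles following any prescribed loops in the exterior of $Z$. By general position, this does not change the fundamental group of the exterior.

### 3.3 A fixed piece

Start with a tubular neighbourhood of an unknotted sphere $S_0\subset S^4$, with meridian $s_0$. Graft three tori $S_1,S_2,S_3$ along parallel meridian circles, and embed them using solid tori $V_i$ as in §3.2.

To the inner face of $S_i$, attach the 2-handle given by a thickened meridian disc of $V_i$, times $I$. What remains of $V_i\times I$ is a 1-handle attached to the exterior. So the exterior now has free fundamental group on $s_0,\dots,s_3$, where $s_i$ is a meridian of $S_i$.

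The torus $c'\times\partial Q$ meets the attaching region of the 2-handle in one disc. Thus $\nu_i=[s_0,s_i]$ is a meridian of the core of that handle. Add a tube along $s_0$ to this core, obtaining a punctured torus $C_i$, and replace the handle by $C_i\times D^2$.

Call the resulting submanifold $X_*\subset S^4$, and its exterior $E_*$. By (F),
$$G=\pi_1E_*=\langle s_0,s_1,s_2,s_3\mid [s_0,\nu_i]=1,\ i=1,2,3\rangle.$$
Hence $H_1(E_*)=\mathbb Z^4$, with basis $e_i=[s_i]$. Since $s_0^{\pm1}s_is_0^{\mp1}=\nu_i^{\pm1}s_i$, the subgroup
$$N_*=\langle s_i,\nu_i : i=1,2,3\rangle$$
is normal. It is the kernel of the $e_0$-coordinate $G\to\mathbb Z$.

We call $S_i$ and $C_i$ for $i=1,2,3$, and all the surfaces grafted below, *sheets*. The sphere $S_0$ is not a sheet. On each sheet reserve a small disc $\delta$ away from all named curves. **All boundary loops, and the homotopies and homologies specifying them, are chosen outside the solid tori $\delta\times\partial D^2$.**

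Choose based loops $\sigma_0,\dots,\sigma_3$ in $\partial X_*$, where $\sigma_i$ is a meridian of $S_i$ with class $e_i$, joined to the base point by a path.

### 3.4 Variables, equations and checks

Let $\mathcal U=\{e_0\pm e_i:i=1,2,3\}$. Graft the following *new surfaces* onto $X_*$ along disjoint knots, with any framings. Each has a symplectic basis beginning with $c,w$, where $c$ is the grafting curve.

1. **Variable tori.** For $1\le a\le n$ and $u=e_0\pm e_i\in\mathcal U$, graft a torus $T_{a,u}$ along a knot representing $\sigma_0\sigma_i^{\pm1}$. Denote its curve $w$ by $w_{a,u}$. Let $w_{0,u}$ denote the curve $c$ of $T_{1,u}$.

2. **Equation surfaces.** For each $k$ and $u,v\in\mathcal U$, graft a surface $F_{k,u,v}$ along a knot representing $\sigma_0$. Its basis is $c,w,p_0,q_0,\dots,p_n,q_n$. Its *relations* are the 1-cycles
$$p_a-w_{a,u},\qquad q_a-\sum_bB_{kab}\,w_{b,v}\qquad(0\le a\le n).$$

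3. **Check surfaces.** For each pair of relations $r,r'$, possibly from different equation surfaces, graft a genus two surface along a knot representing $\sigma_0$. Its basis is $c,w,y,z$. Its two *tests* are the 1-cycles
$$y-2r,\qquad z-2r'.$$

Call the result $X_0$, and let $m$ be the number of sheets. Let $\Pi$ be $\partial X_0$ minus the reserved solid tori and the inner faces of the new surfaces. It is connected. Choose disjoint knots $\gamma_j\subset\Pi$, one homologous in $\Pi$ to each test.

**Lemma 2.** *Let $x\in\mathbb Z^{n+1}$ satisfy $B_k(x,x)=0$ for all $k$, with no condition on $x_0$. There is a smooth embedding $f_x:X_0\to S^4$, with exterior $E_0$, such that:*

1. *$f_x$ is independent of $x$ on $X_*$ and on the thickened check surfaces, and all curves $y,z$ are null-homotopic in $E_0$;*
2. *$\pi_1E_0$ has a normal subgroup generated by $m$ meridians $g_1,\dots,g_m$, one for each sheet, and the quotient is generated by $s_0$;*
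3. *if $x_0=1$, every $\gamma_j$ is null-homologous in $E_0$.*

*Proof.* Write each new surface as $F=T\#F'$, where $T$ carries $c,w$. Fill $T$ by the solid torus $V_0$ with meridian $w-x_ac$ if $F=T_{a,u}$, and with meridian $w$ otherwise.

For a check surface, fill $F'$ by a fixed handlebody $V'$. Embed $V=V_0\natural V'$ as in §3.2, with its 1-handles following null-homotopic loops. Do this first, independently of $x$. This gives (1).

For $F_{k,u,v}$, define $\psi:H_1(F')\to\mathbb Z^4$ by
$$\psi(p_a)=x_au,\qquad\psi(q_a)=\Big(\sum_bB_{kab}x_b\Big)v.$$
Then $\sum_a\psi(p_a)\wedge\psi(q_a)=B_k(x,x)\,u\wedge v=0$. So the four coordinates of $\psi$ have zero cup products with one another, and lie in a Lagrangian summand of $H^1(F')$.

The integral symplectic group acts transitively on Lagrangian summands, and its elements are realized by surface diffeomorphisms. Hence $\psi$ extends over some handlebody $V'$ bounded by $F'$. Embed $V=V_0\natural V'$ so that its 1-handles realize this extension in $H_1(E_*)$. For a variable torus, use $V=V_0$.

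Let $E^+$ be the exterior of $X_*\cup\bigcup(V\times I)$. Then $\pi_1E^+=G$ and $\Pi\subset E^+\subset E_0$. For $a\geq1$ the curve $w_{a,u}$ has class $x_au$ in $H_1(E^+)$, and $w_{0,u}$ has class $u$. If $x_0=1$, all relations and all tests therefore vanish in $H_1(E^+)$. This gives (3).

The space $E_0$ is obtained from $E^+$ by attaching, for each $F$, a product (handlebody)$\times I$ along its two ends. So $\pi_1E_0$ is generated by the image of $G$ and one meridian $\mu_F=\mathrm{pt}\times\partial Q$ for each $F$, based by a path in $E^+$.

The torus $c'\times\partial Q$ shows that $\mu_F$ commutes with an element of $N_*s_0=s_0N_*$. Hence $s_0^{\pm1}\mu_Fs_0^{\mp1}$ are conjugates of $\mu_F$ by elements of $N_*$. The subgroup generated by the $s_i,\nu_i$ with $i\ge1$ and the $\mu_F$ is therefore normal. This gives (2). ∎

### 3.5 Framings, kinks and membranes

Call a framing of $\gamma_j$ *even for $f_x$* if an immersed surface in $S^4$ bounded by $f_x(\gamma_j)$, and leaving $f_x(X_0)$ normally, has even relative normal Euler number. This condition depends only on the framing and the spin structure induced near $\gamma_j$. One full twist reverses it.

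Choose framings that are even for the explicit embedding $f_0$, given by $x=0$. The spin structures induced by $f_x$ and $f_0$ differ by a class in $H^1(X_0;\mathbb Z/2)$. By Lemma 2(1), this class vanishes on all $y,z$. Modulo 2, each test is one of these curves. So **the chosen framings are even for every $f_x$**.

For each word $[g_l,hg_lh^{-1}]$ in $\mathcal R_m$, make two self-plumbings of opposite signs in the reserved piece $\delta\times D^2$ of the $l$-th sheet. Call the result $X_1$. Performing the corresponding finger moves on the core discs $\delta$ turns each $f_x$ into a smooth embedding of $X_1$. The abstract manifold $X_1$ does not depend on the arcs guiding these moves.

Finally, attach $A_j\times D^2$ along each framed knot $\gamma_j$, where $A_j$ has genus $2m+2$ and one boundary component. The result is $X$.

Every step is a finite, effective construction from $P$; none uses a solution. The construction gives $X$ a handle decomposition with one 0-handle and no handles of index greater than two. In particular $\partial X$ is nonempty and connected.

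## 4. A solution gives an embedding

We prove (a)⇒(b). Take a solution $x$ with $x_0=1$, and let $E$ be the exterior of the corresponding embedding of $X_1$.

By (F), (N) and Lemma 2, the group $\pi=\pi_1E$ is generated by $s_0$ and a nilpotent normal subgroup $N$ with $m$ generators. Thus $\pi$ is solvable.

Modulo $[N,N]$, the elements $[s_0,g]$ with $g\in N$ form a normal subgroup with abelian quotient. By (N), every element of $[\pi,\pi]$ is therefore a product of $m+1$ commutators. So $\gamma_j$ bounds a map of a genus $m+1$ surface into $E$.

Add $m+1$ further handles, each with one basis curve mapped to a generator of $\pi$ and the other mapped trivially. After perturbation we have proper generic immersions $A_j\to E$ that are onto on $\pi_1$.

To the test $y-2r$ associate the torus $z\times\partial Q$. To the test $z-2r'$ associate $y\times\partial Q$. These tori lie in $\partial X_1$. Suitably oriented, each has intersection number 1 with its own knot $\gamma_j$ and 0 with the others.

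Since $y$ and $z$ are null-homotopic in $E$, the tori are homologous in $E$ to immersed spheres $R_j$. Thus
$$A_j\cdot R_k=\delta_{jk},\qquad R_j\cdot R_k=0,$$
the second equality because $E\subset S^4$. After cusp homotopies, the $R_j$ have trivial normal bundles.

Compute $A_j\cdot A_j$ using the chosen framing. It is even by §3.5. By connected sums with spheres, replace the $A_j$ simultaneously by
$$A_j-\tfrac12(A_j\cdot A_j)R_j-\sum_{k>j}(A_j\cdot A_k)R_k.$$
Genus and surjectivity on $\pi_1$ are unchanged. Now $A_j\cdot A_k=0$ for all $j,k$, including $j=k$. Cusp homotopies make each signed count of double points zero.

By (E), the $A_j$ can be disjointly and locally flatly embedded. Their relative normal Euler numbers equal $A_j\cdot A_j=0$, so the boundary framings extend. The union of $X_1$ with their normal disc bundles is a copy of $X$ in $S^4$. It misses a point, so $X$ embeds in $\mathbb R^4$. ∎

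## 5. Recovering a rational solution

Call the cores of $S_0,\dots,S_3$ and of the new surfaces *distinguished*. They are closed, generically immersed in the interior of $X$, and pairwise disjoint. The sphere $S_0$ is embedded. Put $S=S_0\cup\dots\cup S_3$.

A *linking system* consists of classes $\phi_F\in H^1(X-F)$, one for each distinguished surface, such that:

- the left side of (1) vanishes for every triple of distinct distinguished surfaces;
- writing $\phi_i=\phi_{S_i}$, the four integers $d_i=\phi_i(\sigma_i)$ are nonzero.

**Lemma 3.** *Given a linking system, there are $i\in\{1,2,3\}$ and $x\in\mathbb Q^{n+1}$ with $x_0=1$ and all $B_k(x,x)=0$, such that*
$$\phi_0(w_{a,e_0+e_i})=\phi_0(w_{a,e_0-e_i})=d_0x_a\quad\text{for all }a. \tag{3}$$

*Proof.* Define
$$\Phi=(\phi_0/d_0,\dots,\phi_3/d_3):H_1(X-S)\to\mathbb Q^4.$$
A meridian disc of $S_i$ misses the other $S_j$, so $\Phi(\sigma_i)=e_i$.

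Apply the triple identity to $S_i,S_j$ and a new surface $F$. Any term evaluated on the sphere $S_0$ is zero. On a torus $S_i$, a nonseparating curve bounds $C_i$, which misses all other distinguished surfaces. Both classes in the term on $S_i$ vanish on this curve, so that term is also zero.

Hence $\langle\phi_i\phi_j,F\rangle=0$ for all $i,j$. Summing over the pairs $(\alpha,\beta)$ of the symplectic basis of $F$, we get
$$\sum\Phi(\alpha)\wedge\Phi(\beta)=0\quad\text{in }\Lambda^2\mathbb Q^4. \tag{4}$$

For $T_{a,u}$, this says $u\wedge\Phi(w_{a,u})=0$. Thus $\Phi(w_{a,u})=x^u_a\,u$ for a vector $x^u\in\mathbb Q^{n+1}$ with $x_0^u=1$.

Each test bounds in $X-S$, so $\Phi(y)=2\Phi(r)$ and $\Phi(z)=2\Phi(r')$. Since $\Phi(c)=e_0$ on a check surface, (4) gives
$$\Phi(r)\wedge\Phi(r')=0\quad\text{in }\Lambda^2(\mathbb Q^4/\mathbb Qe_0)$$
for every pair of relations. Therefore $e_0$ and all the $\Phi(r)$ span a subspace $L$ of dimension at most two.

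Two of $e_1,e_2,e_3$, say $e_i$ and $e_j$, are independent modulo $L$. Take $u=e_0\pm e_i$ and $v=e_0+e_j$. Equation (4) for $F_{k,u,v}$ becomes
$$B_k(x^u,x^v)\,u\wedge v=0\quad\text{in }\Lambda^2(\mathbb Q^4/L).$$
So $B_k(x^u,x^v)=0$ for all $k$. The forms (2) give $x^u=x^v$ for both choices of $u$. This common vector is the required $x$. ∎

## 6. The 2-complex

For each $i=0,\dots,3$, choose a small ball about an embedded point $o$ of $S_i$, missing the other distinguished surfaces. Triangulate it as the join
$$o*\partial[123]*\partial[456],$$
so that it meets $S_i$ in the disc $o*\partial[456]$. The circle $\partial[123]$ is a meridian of $S_i$. The 2-skeleton of this ball is the 2-skeleton of a 6-simplex with the open triangles $[123]$ and $[456]$ removed.

Triangulate $X$ so that the distinguished surfaces and subdivisions of these four skeleta are subcomplexes. Subdivide barycentrically, and let $K$ be the 2-skeleton. Clearly (b)⇒(c).

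If $Z$ is a union of distinguished surfaces, it is a full subcomplex. Thus $X-Z$ deformation retracts to the subcomplex spanned by the remaining vertices, and $K-Z$ deformation retracts to its 2-skeleton. Consequently
$$\pi_1(K-Z)\cong\pi_1(X-Z). \tag{5}$$

Now suppose $K\subset\mathbb R^4\subset S^4$. Linking numbers and (5) define classes $\phi_F$, which satisfy the triple identities by Lemma 1.

**Each $d_i$ is odd.** Approximate the embedding closely by a generic PL map. In the chosen ball's skeleton, fill $[123]$ and $[456]$ by generic discs in $\mathbb R^4$. Let $S_i^\circ$ be the part of $S_i$ outside the ball.

The triangles disjoint from $[456]$ form the sphere $\partial[o123]$. This sphere meets the cycle $[456]\cup S_i^\circ$ evenly, and its three faces containing $o$ miss $S_i^\circ$. So the pairs containing $[456]$ contribute $[123]\cdot S_i^\circ$ modulo 2 to the count in (VK).

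The only other contribution is $[123]\cdot(o*\partial[456])$. The total is $[123]\cdot S_i\equiv d_i$, so $d_i$ is odd.

We therefore have a linking system. Take $i$ and $x$ from Lemma 3.

**The vector $x$ is integral.** Suppose $x_a\notin\mathbb Z$. Some prime power $q=p^f$ then divides $d_0$ but not the integer $d_0x_a$. Let $W=S^4-S_0$, and let $\widetilde W$ be the cyclic cover defined by linking number with $S_0$ modulo $q$.

Alexander duality gives $H_2(W;\mathbb F_p)=0$. The module
$$\mathbb F_p[\mathbb Z/q]=\mathbb F_p[t]/(t-1)^q$$
has a finite filtration with trivial quotients $\mathbb F_p$. Hence $H_2(\widetilde W;\mathbb F_p)=0$. So $H_2(\widetilde W)$ is $p$-divisible and has no nonzero homomorphism to $\mathbb Z$. In particular,
$$\text{the intersection form of }\widetilde W\text{ vanishes.} \tag{6}$$

On the grafting curve of the torus $S_i$, the class $\phi_0$ has value $\pm d_0$. On the curve bounding $C_i$ it has value zero. So the map of this torus lifts to $\widetilde W$. Let $Z$ be the full preimage of $S_i$.

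Using (5), regard $\sigma_0,\sigma_i$ as based loops in $K-S$. They lift to closed loops $\tilde\sigma_0,\tilde\sigma_i$ at a common base point. Let $\tau\ne1$ be the deck transformation corresponding to $d_0x_a$.

The torus $T_{a,e_0\pm e_i}$ gives a homotopy of $\sigma_0\sigma_i^{\pm1}$ to itself in $K-S$. By (3), its lift joins the lifted loop to its $\tau$-translate. Thus
$$(1-\tau)(\tilde\sigma_0\pm\tilde\sigma_i)=0\quad\text{in }H_1(\widetilde W-Z)$$
for both signs. Subtracting gives
$$2(1-\tau)\tilde\sigma_i=0. \tag{7}$$

Choose a round open ball $O\subset W$ about the point $o\in S_i$. Choose an embedded disc neighbourhood $\Delta\subset S_i\cap O$ of $o$, and then a smaller ball $O'$ about $o$ with $O'\cap S_i\subset\Delta$.

Slide $\partial[123]$ along its cone towards $o$ until it becomes a loop $\lambda\subset O'-S_i$. It is freely homotopic to $\sigma_i^{\pm1}$ in $K-S$, so (7) holds for every lift of $\lambda$.

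Choose a lift $\widetilde S$ of the torus, and let $\widetilde O'$ be the lift of $O'$ containing its point over $o$. By the choice of $O'$, the cycle $\widetilde S$ misses $\tau\widetilde O'$. The lift of $\lambda$ in $\widetilde O'$ bounds a singular disc $D$ there, and
$$D\cdot\widetilde S=\pm d_i,\qquad \tau D\cdot\widetilde S=0.$$
By (7), a chain in $\widetilde W-Z$ completes $2D-2\tau D$ to a cycle. Its intersection number with $\widetilde S$ is $\pm2d_i\ne0$, contradicting (6).

Thus $x$ is an integer solution, and (c)⇒(a). ∎

## 7. The closed 3-manifold

### 7.1 The Whitehead piece

Let $Y\to T^2$ be the circle bundle of Euler number one. It has a connection form $\vartheta$ whose differential is the pulled-back unit area form. We orient $Y$ so that $\int_Y\vartheta\wedge d\vartheta=1$.

Let $\alpha,\beta$ be closed 1-forms with integral periods on a closed 3-manifold. If the associated map to $T^2$ lifts, up to homotopy, to a map $f$ to $Y$, then
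$$\deg f=\int\theta\wedge d\theta\qquad\text{whenever }d\theta=\alpha\wedge\beta. \tag{8}$$
Indeed, after homotopy lifting we may take $\theta=f^*\vartheta$. By Stokes' theorem the integral is independent of the primitive.

Let $V'$ be the result of 0-surgery on the untwisted Whitehead curve in $V=S^1\times D^2$. Then $H^1(V')$ has a basis represented by closed forms $\xi,\upsilon$. Near the boundary, $\xi$ is the unit angular form of the $S^1$ factor, and $\upsilon=0$.

The class of $\xi\wedge\upsilon$ in $H^2(V',\partial V';\mathbb R)$ pairs trivially with both $\xi$ and $\upsilon$. By duality, $\xi\wedge\upsilon=d\theta$ for a form $\theta$ supported in the interior.

The manifold $V'\cup(-V)$ is 0-surgery on the Whitehead link, which is $\pm Y$ (see [BB, §2]). The extended classes $\xi,\upsilon$ are a basis of its first cohomology. They define the bundle projection up to homotopy and an automorphism of $T^2$. So (8) gives
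$$\int_{V'}\theta\wedge d\theta=\pm1. \tag{9}$$
This is the Sato–Levine invariant, which detects the twisted order two tree of [CST].

### 7.2 Definition of $M$

List the belt circles of the 2-handles of $X$, together with one band sum of each pair of them. Using parallel cocores, we arrange that the listed curves bound disjoint properly embedded discs in $X$.

Put $b=b_1(\partial X)$. Take $b+1$ parallel copies of each listed curve and its disc, and denote all these copies by $\eta_j$, $j\in J$. Replace a tubular neighbourhood of each $\eta_j$, framed by its disc, by a copy of $V'$. Use the same handedness throughout. The result is $M$.

A neighbourhood of each disc is a 4-ball, in whose boundary the Whitehead curve is unknotted. Removing a neighbourhood of a standard slice disc for that curve performs the required surgery on $\partial X$. So $M$ embeds smoothly in the interior of $X$. This proves (b)⇒(d), and (d)⇒(e) is immediate.

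Represent a class $\alpha\in H^1(\partial X)$ by $\alpha(\eta_j)$ times the angular form on the $j$-th solid torus. Replacing this form by $\alpha(\eta_j)\xi_j$ gives a splitting
$$H^1(M)=H^1(\partial X)\oplus H,\qquad H=\bigoplus_{j\in J}\mathbb Z\upsilon_j.$$
On each copy of $V'$, all our representing forms are constant linear combinations of two forms. Hence triple products on $M$ equal the triple products of the projections to $H^1(\partial X)$. For $\alpha\in H^1(M)$, write $\alpha(\eta)$ for the value of its projection on $\eta$.

### 7.3 An embedding gives a solution

Suppose $M\subset S^4$. Let $U_1,U_2$ be the unions of $M$ with its two complementary components. We use Čech cohomology, so no tameness is needed. Mayer–Vietoris and Alexander duality give
$$H^k(U_1)\oplus H^k(U_2)\cong H^k(M)\quad(k=1,2),\qquad H^3(U_i)=0.$$
Let $L_i$ be the image of $H^1(U_i)$. Then $H^1(M)=L_1\oplus L_2$, and triple products vanish on each $L_i$.

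**One of $L_1,L_2$ annihilates all belt circles.** Take $\alpha\in L_i$ and $\beta=\sum n_j\upsilon_j\in L_i\cap H$. Then
$$\alpha\wedge\beta=d\Big(\sum_j\alpha(\eta_j)\,n_j\,\theta_j\Big).$$
After multiplying $\beta$ by a positive integer, the integral cup product $\alpha\beta$ vanishes on $M$. The product of the extended classes then vanishes on $U_i$, since $H^2(U_i)\to H^2(M)$ is injective.

The associated map $U_i\to T^2$ therefore lifts to $Y$. Its restriction to $M$ has degree zero, because $H^3(U_i)=0$. By (8) and (9),
$$\sum_j\alpha(\eta_j)^2n_j^2=0. \tag{10}$$

The direct sum $(L_1\cap H)\oplus(L_2\cap H)$ has rank at least $b_1(M)-2b=|J|-b$. Suppose neither $L_i$ annihilates a listed curve $\eta$. By (10), every element of this direct sum has zero coordinates at the $b+1$ copies of $\eta$. Its rank is then at most $|J|-b-1$, a contradiction.

So each listed curve is annihilated by $L_1$ or by $L_2$. If one belt circle were annihilated only by $L_1$, and another only by $L_2$, their band sum would be annihilated by neither. This proves the claim.

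Say $L_2$ annihilates all belt circles. The manifold $X$ is built from its boundary by attaching 2-handles along those circles, and then handles of higher index. Thus the projection of $L_2$ extends over $X$. If $L$ denotes the projection of $L_1$, we obtain
$$H^1(\partial X)=L+\operatorname{im}H^1(X), \tag{11}$$
and triple products vanish on $L$.

**Each distinguished surface has a linking class in $X$.** It suffices to show that its dual class maps to zero in $H^2(X)$. That class vanishes on $X_1$, because $X_1$ embeds in $S^4$ by means of $f_0$.

The classes dual to the properly embedded solid tori $z\times Q$ and $y\times Q$ evaluate on the $\gamma_j$ as a dual basis. Hence $H^1(X_1)\to H^2(X,X_1)$ is onto. It follows that $H^2(X)\to H^2(X_1)$ is injective, as required.

By (11), we can add classes from $H^1(X)$ so that all these linking classes restrict into $L$. By Lemma 1 they form a linking system, with $d_i=\pm1$. Lemma 3 gives a rational solution, and (3) shows that it is integral.

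This proves (e)⇒(a) and completes the proof of the theorem. ∎
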